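\documentclass[11pt]{amsproc}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsfonts}
\theoremstyle{plain}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\cspan}{\overline{\operatorname{span}}\,}

\begin{document}
\title[Smooth partitions of unity and extensions]{Smooth partitions of unity and
extensions on nonseparable Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Smooth bump function, partition of unity, smooth extension, Banach space.}

\begin{abstract}
We prove that every Banach space with a $C^{\infty}$ bump function admits
$C^{\infty}$ partitions of unity. Consequently, a map on a closed subset of such a
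space has a $C^{\infty}$ extension as soon as it has one near each point. For finite
$p$, a $C^{p+1}$ bump gives the same conclusions in the class $C^{p}$.
\end{abstract}
\maketitle

\section{Introduction}

This note concerns the passage from local to global in the smooth extension problem.
All Banach spaces are real, all derivatives are Fr\'echet derivatives, and
$1\leq p\leq\infty$. Let $A$ be a closed subset of a Banach space $X$. Call a function
$f:A\to\mathbb{R}$ \emph{locally $C^{p}$-extendable} if every point of $A$ has an open
neighbourhood $U$ in $X$ carrying a $C^{p}$ function which agrees with $f$ on $A\cap U$.
For which spaces $X$ does every such $f$ extend to a $C^{p}$ function on the whole of $X$?

One condition is plainly necessary. Take $A=\{0\}\cup\{x:\|x\|\geq1\}$, and let $f$ be
$1$ at the origin and $0$ on the rest of $A$. An extension of $f$ is a $C^{p}$
\emph{bump function}, that is, a nonzero $C^{p}$ function with bounded support. Another
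condition is plainly sufficient: local extensions can be glued together if $X$ admits
$C^{p}$ partitions of unity. So we are led to a long-standing problem in the theory of
smooth Banach spaces:

\smallskip
\begin{center}
\emph{Does a space with a $C^{p}$ bump function admit $C^{p}$ partitions of unity?}
\end{center}
\smallskip

\noindent An equivalent question is whether one smooth bump is enough to approximate all
continuous functions uniformly by smooth ones. The problem is discussed, for instance, in
\cite[Chapter VIII]{DGZ}, \cite{H1}, \cite{HH} and \cite[Section 5.5]{HWZ}.

For separable spaces the answer is positive, by a 1966 theorem of Bonic and Frampton
\cite{BF} which rests on the Lindel\"of property. Toru\'nczyk \cite{To} showed that in
general one has to find a $\sigma$-locally finite base made of cozero sets of smooth
functions, and he found one in every Hilbert space and in $c_{0}(\Gamma)$. Since then a
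positive answer has been obtained under various additional hypotheses, among them the
following.

\begin{enumerate}
\item $X$ is weakly compactly generated (Godefroy, Troyanski, Whitfield and Zizler
\cite{GTWZ}).

\item $X^{*}$ is weakly compactly generated (McLaughlin \cite{Mc}), or $X^{*}$ is an
Asplund space (Fry, see \cite[Theorem 24.8.12]{VSD}).

\item $X$ has a suitable map into some $c_{0}(\Gamma)$, together with smooth maps that
approximately reconstruct a point from its large coordinates (Haydon \cite{H1}; see also
Johanis \cite{J}).

\item $X=C(K)$ for a compact space $K$ (H\'ajek and Haydon \cite{HH}).
\end{enumerate}

\noindent Very recently Wang \cite{Wa} obtained even real analytic approximation on
nonseparable spaces with a separating polynomial; these spaces are superreflexive. The
trouble with the general case is that a smooth space can have very little structure. The
Ciesielski--Pol space has a $C^{\infty}$ norm and no bounded linear injection into any
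$c_{0}(\Gamma)$ (see \cite[Chapter VI]{DGZ}), and some of Haydon's tree spaces \cite{H2}
have a $C^{\infty}$ bump and no equivalent smooth norm.

\medskip

Here we solve the problem for $p=\infty$, with no additional hypothesis:
\emph{a Banach space admits $C^{\infty}$ partitions of unity if and only if it has a
$C^{\infty}$ bump function.} This applies in particular to every space with an equivalent
$C^{\infty}$ norm. Such partitions then exist on every paracompact smooth manifold
modelled on the space. For $p=\infty$ the question in our first paragraph therefore has a
complete answer: the spaces asked for are exactly those with a $C^{\infty}$ bump. For
finite $p$ we prove that a $C^{p+1}$ bump yields $C^{p}$ partitions of unity. Our argument
does not decide whether this loss of one derivative can be avoided.

\medskip

Our starting point was the paper of Azagra, Fry and Keener \cite{AFK}. They prove that, if
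$X^{*}$ is separable, $C^{1}$ functions extend from closed subspaces of $X$ and, under a
stronger differentiability assumption, from closed subsets. Their method was carried over
to nonseparable spaces in \cite{JS} and \cite{JZ}, under the assumption that Lipschitz
functions have smooth Lipschitz approximations, a property which already implies that
$C^{1}$ partitions of unity exist. Those papers start from first order data on the set.
In higher order such data do not suffice, since Whitney's theorem fails in the class
$C^{3}$ even on $\ell_{2}$ \cite{We}. It is then natural to assume local extendability, as
Atkin \cite{At} does in his work on certain separable spaces without smooth bumps. We also
obtain, on every space with a $C^{\infty}$ bump, a Tietze theorem in which the extension is
$C^{\infty}$ off the given set. For weakly compactly generated spaces this is contained in
\cite[Proposition VIII.3.8]{DGZ}.

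\medskip

The idea of the proof is that, although $X$ may have no useful linear coordinates, $X^{*}$
always has them. This goes back to Tacon \cite{Ta} and to John and Zizler \cite{JoZ}, and
it holds for all Asplund spaces by the theorem of Fabian and Godefroy \cite{FG}. If $b$ is
a smooth bump, the coordinates of $b'(tx+z)$ are smooth functions of $x$, and locally only
finitely many of them are large. For a fixed $z$ they need not determine $x$. We therefore
choose $z$ adaptively: the coordinates found so far supply new vectors $z$, and these
reveal new coordinates. Ekeland's variational principle shows that the vectors produced in
this way come arbitrarily close to $x$. The scheme of locally finite coordinates followed
by a reconstruction is that of \cite{To} and \cite{H1}, and the derivative of a norm has
been used to transfer renormings from $X^{*}$ to $X$ in \cite{MOTV}.

\medskip

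We write $B(x;r)$ for the open ball of centre $x$ and radius $r$, $B_{X}$ for the closed
unit ball, and $\dens X$ for the least infinite cardinal $\kappa$ such that $X$ has a dense
subset of cardinality at most $\kappa$. The support $\supp u$ of a function is the closure
of $\{u\neq0\}$. An indexed family of functions is \emph{locally finite} if each point has a
neighbourhood on which all but finitely many of them vanish. A manifold \emph{admits
$C^{p}$ partitions of unity} if for every open cover there is a locally finite family of
nonnegative $C^{p}$ functions with sum $1$, each supported in a member of the cover.
Manifolds are Hausdorff, and $\infty+1=\infty$. We say that a subspace $Y\subset X$
\emph{norms} $g\in X^{*}$ if $\|g|_{Y}\|=\|g\|$. The set of functionals normed by $Y$ is
norm closed. Other terminology is as in \cite{DGZ}.

\section{Main Results}

\noindent Suppose that $X$ has a bump function of class at least $C^{1}$. After a
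translation, a dilation, and composition with a $C^{\infty}$ function of one variable, we
obtain a bump $b$ of the same class such that
\begin{equation}\label{bump}
0\leq b\leq1,\qquad b=1\text{ near }0,\qquad b(x)=0\text{ for }\|x\|\geq1 .
\end{equation}
In particular $b':X\to X^{*}$ is norm continuous and $b'(0)=0$. We shall need two lemmas
about such a function. Part (1) of the first is standard (see \cite[Chapter II]{DGZ}).
Part (2) is what will allow us to recover a point from derivatives.

\begin{lemma}\label{ekeland}
Let $b$ be a $C^{1}$ function on a Banach space $X$ satisfying \eqref{bump}, and let
$Z\subset X$ be a closed subspace.
\begin{enumerate}
\item The set $\{\lambda\,b'(w)|_{Z}:\lambda\in\mathbb{R},\ w\in Z\}$ is norm dense in
$Z^{*}$.
\item If a closed subspace $Y\subset Z$ norms $b'(w)$ for every $w\in Z$, then $Y=Z$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.\ \ }Let $\varphi\in Z^{*}$ and $\varepsilon>0$. Define
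$\Phi=1/b-\varphi$ on $Z$, with the value $+\infty$ where $b=0$. This function is lower
semicontinuous, finite at $0$, and bounded below by $1-\|\varphi\|$. Since $Z$ is complete,
Ekeland's variational principle \cite{E} gives $w\in Z$ with $\Phi(w)<\infty$ and
\[
\Phi(v)\geq\Phi(w)-\varepsilon\|v-w\|\qquad\text{for all }v\in Z.
\]
As $b(w)>0$, the function $\Phi$ is differentiable at $w$, and it follows that
\[
\big\|-b(w)^{-2}\,b'(w)|_{Z}-\varphi\big\|\leq\varepsilon .
\]
This proves (1).

Under the hypothesis of (2), each $\varphi=\lambda\,b'(w)|_{Z}$ with $w\in Z$ satisfies
$\|\varphi|_{Y}\|=|\lambda|\,\|b'(w)\|\geq\|\varphi\|$. By (1), the inequality
$\|\varphi|_{Y}\|\geq\|\varphi\|$ holds for all $\varphi\in Z^{*}$. So no nonzero functional
on $Z$ vanishes on $Y$, and $Y=Z$ by the Hahn--Banach theorem. $\blacksquare$

\medskip

The second lemma provides coordinates on the dual space. It is a known consequence of the
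projectional resolutions of the identity constructed in \cite{Ta}, \cite{JoZ} and \cite{FG}.
We include a proof along the same lines, since in our setting it is short.

\begin{lemma}\label{coordinates}
Let $X$ be a Banach space with a $C^{1}$ bump function. There are a set $\Gamma$,
functionals $\xi_{\gamma}\in X^{**}$ with $\|\xi_{\gamma}\|\leq1$, and separable subspaces
$E_{\gamma}\subset X^{*}$ $(\gamma\in\Gamma)$ such that, for every $g\in X^{*}$,
\begin{enumerate}
\item the set $\{\gamma:|\xi_{\gamma}(g)|>\varepsilon\}$ is finite for each $\varepsilon>0$,
and
\item $g\in\cspan\bigcup\{E_{\gamma}:\xi_{\gamma}(g)\neq0\}$.
\end{enumerate}
\end{lemma}

\noindent\textbf{Proof of the Lemma.\ \ }Take $b$ as in \eqref{bump}. For a closed subspace
$V\subset X$ put
\[
L(V)=\cspan\{b'(v):v\in V\}\subset X^{*}.
\]
Since $b'$ is continuous, it is enough here to let $v$ run through a dense subset of $V$.
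Hence $\dens L(V)\leq\dens V$, and for every chain $\{V_{i}\}$ of closed subspaces we have
\begin{equation}\label{chain}
L\Big(\overline{\textstyle\bigcup_{i}V_{i}}\Big)=\overline{\textstyle\bigcup_{i}L(V_{i})}.
\end{equation}
Call $V$ \emph{admissible} if it norms every element of $L(V)$. Both $\{0\}$ and $X$ are
admissible. By \eqref{chain}, so is the closure of the union of a chain of admissible
subspaces.

\begin{claim}\label{admissible}
Let $W$ be an admissible subspace.
\begin{enumerate}
\item[(a)] Every closed subspace $U\subset W$ is contained in an admissible $V\subset W$ with
$\dens V=\dens U$.
\item[(b)] Each $g\in X^{*}$ agrees on $W$ with exactly one element $P_{W}g$ of $L(W)$. The
map $P_{W}$ is a linear projection onto $L(W)$ of norm at most $1$, and $P_{V}P_{W}=P_{V}$
for every admissible $V\subset W$.
\end{enumerate}
\end{claim}

\noindent\textbf{Proof of the Claim.\ \ }(a) Let $\kappa=\dens U$ and $U_{0}=U$. Suppose that
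$U_{n}\subset W$ has been defined and has density $\kappa$. Then $L(U_{n})\subset L(W)$ has a
dense subset of cardinality at most $\kappa$. For each $g$ in this subset choose a sequence in
$B_{W}$ along which $g$ tends to $\|g\|$, and let $U_{n+1}$ be the closed span of $U_{n}$ and
all these sequences. Then $\dens U_{n+1}=\kappa$, and $U_{n+1}$ norms every element of
$L(U_{n})$. By \eqref{chain}, $V=\overline{\bigcup_{n}U_{n}}$ is admissible.

(b) The restriction map $L(W)\to W^{*}$ is a linear isometry, so its range is closed. The
range is also dense, by Lemma \ref{ekeland}(1). Thus this map is a bijection, and $P_{W}g$ is
the preimage of $g|_{W}$. This gives all the assertions but the last. For the last,
$P_{V}P_{W}g$ belongs to $L(V)$ and agrees with $g$ on $V$. $\blacksquare$

\medskip

We now prove the following by transfinite induction on $\dens W$: for every admissible $W$
there are functionals $\xi_{\gamma}\in L(W)^{*}$ of norm at most $1$ and separable subspaces
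$E_{\gamma}\subset X^{*}$ such that (1) and (2) hold for all $g\in L(W)$. The Lemma is the
case $W=X$, because $L(X)=X^{*}$ by Lemma \ref{ekeland}(1).

If $W$ is separable, so is $L(W)$. Choose a sequence $\{\xi_{n}\}$ in $L(W)^{*}$ which
separates points and satisfies $\|\xi_{n}\|\leq1/n$, and put $E_{n}=L(W)$ for all $n$.

Suppose that $\mu=\dens W$ is uncountable. Regard $\mu$ as an initial ordinal, and let
$\{w_{\alpha}:\alpha<\mu\}$ be dense in $W$. Define admissible subspaces $V_{\alpha}\subset W$
for $\alpha\leq\mu$ as follows. Start with $V_{0}=\{0\}$. Obtain $V_{\alpha+1}$ by applying
Claim \ref{admissible}(a) to $V_{\alpha}+\mathbb{R}w_{\alpha}$. At a limit ordinal take the
closure of the union of the preceding subspaces. Then $V_{\mu}=W$, and
$\dens V_{\alpha}\leq\max\{|\alpha|,\aleph_{0}\}<\mu$ for $\alpha<\mu$. Write
$P_{\alpha}=P_{V_{\alpha}}$ and, for $\alpha<\mu$, $Q_{\alpha}=P_{\alpha+1}-P_{\alpha}$. The
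operator $Q_{\alpha}$ takes values in $L(V_{\alpha+1})$ and has norm at most $2$.

Fix $g\in L(W)$. For every limit ordinal $\lambda\leq\mu$ we have
\begin{equation}\label{continuity}
\lim_{\alpha\uparrow\lambda}\|P_{\alpha}g-P_{\lambda}g\|=0 .
\end{equation}
Indeed, given $\varepsilon>0$, by \eqref{chain} there are $\beta<\lambda$ and
$h\in L(V_{\beta})$ with $\|P_{\lambda}g-h\|<\varepsilon$. For $\beta\leq\alpha<\lambda$ we then
have $\|P_{\alpha}g-h\|=\|P_{\alpha}(P_{\lambda}g-h)\|<\varepsilon$.

Two facts follow from \eqref{continuity}. First, for each $\varepsilon>0$ only finitely many
$\alpha$ satisfy $\|Q_{\alpha}g\|>\varepsilon$. Otherwise there would be a strictly increasing
sequence $\{\alpha_{n}\}$ of such ordinals, with supremum $\lambda$, although both
$P_{\alpha_{n}}g$ and $P_{\alpha_{n}+1}g$ converge to $P_{\lambda}g$. Second, transfinite
induction on $\beta$ gives $P_{\beta}g\in\cspan\{Q_{\alpha}g:\alpha<\beta\}$, and so
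\begin{equation}\label{span}
g=P_{\mu}g\in\cspan\{Q_{\alpha}g:\alpha<\mu\}.
\end{equation}

For each $\alpha<\mu$ let $\{\xi_{\gamma}^{\alpha},E_{\gamma}^{\alpha}\}_{\gamma\in\Gamma_{\alpha}}$
be given by the inductive hypothesis for $V_{\alpha+1}$. For $\alpha<\mu$ and
$\gamma\in\Gamma_{\alpha}$ define
\[
\xi_{(\alpha,\gamma)}=\tfrac12\,\xi_{\gamma}^{\alpha}\circ Q_{\alpha}|_{L(W)},\qquad
E_{(\alpha,\gamma)}=E_{\gamma}^{\alpha}.
\]
These functionals have norm at most $1$. If $|\xi_{(\alpha,\gamma)}(g)|>\varepsilon$, then
$\|Q_{\alpha}g\|>2\varepsilon$. This leaves finitely many $\alpha$, and for each of them the
inductive hypothesis leaves finitely many $\gamma$. So (1) holds. Each $Q_{\alpha}g$ lies in the
closed span of those $E_{(\alpha,\gamma)}$ for which $\xi_{(\alpha,\gamma)}(g)\neq0$, and (2)
follows from \eqref{span}. $\blacksquare$

\bigskip

We come to the main step, which produces a $\sigma$-locally finite base of smooth cozero sets.
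From now on $\theta$ denotes the $C^{\infty}$ function on $\mathbb{R}$ given by
$\theta(t)=e^{-1/t}$ for $t>0$ and $\theta(t)=0$ for $t\leq0$.

\begin{theorem}\label{base}
Let $1\leq p\leq\infty$, and let $X$ be a Banach space with a $C^{p+1}$ bump function. Then
there are locally finite families $\mathcal{F}_{1},\mathcal{F}_{2},\dots$ of nonnegative $C^{p}$
functions on $X$ with the following property: for every $x\in X$ and $r>0$, some
$u\in\bigcup_{n}\mathcal{F}_{n}$ satisfies $u(x)>0$ and $\supp u\subset B(x;r)$.
\end{theorem}

\noindent\textbf{Proof.\ \ }Let $b$ be a $C^{p+1}$ function satisfying \eqref{bump}, so that
$b':X\to X^{*}$ is of class $C^{p}$. Let $\Gamma$, $\xi_{\gamma}$ and $E_{\gamma}$ be as in
Lemma \ref{coordinates}.

For each finite set $F\subset\Gamma$ the space $E(F)=\cspan\bigcup_{\gamma\in F}E_{\gamma}$ is
separable; here $E(\emptyset)=\{0\}$. So we may fix a nonempty countable set $N(F)\subset B_{X}$
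such that
\begin{equation}\label{norming}
\|g\|=\sup_{v\in N(F)}|g(v)|\qquad\text{for all }g\in E(F).
\end{equation}
Let $D(F)$ be the set of all linear combinations with rational coefficients of elements of
$\bigcup_{G\subset F}N(G)$. Then $D(F)$ is countable, and
\begin{equation}\label{monotone}
N(F)\subset D(F)\subset D(F')\qquad\text{whenever }F\subset F'.
\end{equation}
Fix an enumeration $D(F)=\{z_{j}(F):j\in\mathbb{N}\}$, with repetitions allowed.

By a \emph{string} we mean a finite sequence $s=(\gamma_{1},\dots,\gamma_{k})\in\Gamma^{k}$, where
$k\geq0$. We write $[s]_{i}=\{\gamma_{1},\dots,\gamma_{i}\}$, so that $[s]_{0}=\emptyset$, and
$[s]=[s]_{k}$. Let $\Sigma$ be the countable set of all finite sequences
\[
\sigma=\big((t_{1},j_{1},\delta_{1}),\dots,(t_{k},j_{k},\delta_{k})\big),\qquad k\geq0,
\]
in which $t_{i}\in\mathbb{Q}$, $j_{i}\in\mathbb{N}$, and $\delta_{i}$ is a positive rational. For
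$\sigma\in\Sigma$ and a string $s$ of the same length $k$, define
\begin{equation}\label{tests}
h_{\sigma,s}(x)=\prod_{i=1}^{k}\theta\Big(\big[\xi_{\gamma_{i}}\big(b'\big(t_{i}x+
z_{j_{i}}([s]_{i-1})\big)\big)\big]^{2}-\delta_{i}^{2}\Big),\qquad x\in X.
\end{equation}
The empty product is $1$. Each $h_{\sigma,s}$ is a nonnegative $C^{p}$ function on $X$. Observe
that the translation in the $i$th factor depends on $\gamma_{1},\dots,\gamma_{i-1}$, but not on
$\gamma_{i}$.

\begin{claim}\label{locfin}
For each $\sigma\in\Sigma$ of length $k$, the family $\{h_{\sigma,s}\}_{s\in\Gamma^{k}}$ is
locally finite.
\end{claim}

\noindent\textbf{Proof of the Claim.\ \ }We use induction on $k$. For $k=0$ there is only one
function. Let $k\geq1$, let $\sigma'$ consist of the first $k-1$ terms of $\sigma$, and fix
$x_{0}\in X$. By the inductive hypothesis there are a neighbourhood $U$ of $x_{0}$ and a finite
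set $S\subset\Gamma^{k-1}$ such that $h_{\sigma',s'}=0$ on $U$ for all $s'\notin S$. For $s'\in S$
consider the continuous map
\[
G_{s'}:X\to X^{*},\qquad G_{s'}(x)=b'\big(t_{k}x+z_{j_{k}}([s'])\big).
\]
Since $S$ is finite, we can shrink $U$ so that $\|G_{s'}(x)-G_{s'}(x_{0})\|<\delta_{k}/2$ for all
$x\in U$ and $s'\in S$.

Suppose that $s=(s',\gamma)$ and that $h_{\sigma,s}(x)\neq0$ for some $x\in U$. Then $s'\in S$ and
$|\xi_{\gamma}(G_{s'}(x))|>\delta_{k}$. As $\|\xi_{\gamma}\|\leq1$, we get
$|\xi_{\gamma}(G_{s'}(x_{0}))|>\delta_{k}/2$. By Lemma \ref{coordinates}(1), for each $s'\in S$
only finitely many $\gamma$ satisfy this inequality. $\blacksquare$

\begin{claim}\label{recover}
For every $x\in X$ and $\varepsilon>0$ there are $\sigma\in\Sigma$, a string $s$ of the same
length, and $j\in\mathbb{N}$ such that
\[
h_{\sigma,s}(x)>0\qquad\text{and}\qquad\|x-z_{j}([s])\|<\varepsilon .
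\]
\end{claim}

\noindent\textbf{Proof of the Claim.\ \ }Fix $x$. Call a string $s=(\gamma_{1},\dots,\gamma_{k})$
\emph{active} if for each $i=1,\dots,k$ there are $t\in\mathbb{Q}$ and $z\in D([s]_{i-1})$ with
\[
\xi_{\gamma_{i}}\big(b'(tx+z)\big)\neq0 .
\]
By \eqref{tests}, $s$ is active exactly when $h_{\sigma,s}(x)>0$ for some $\sigma$. The empty
string is active. By \eqref{monotone}, the concatenation of two active strings is active. So the
sets $[s]$, with $s$ active, are directed by inclusion. Put
\[
D=\bigcup_{s\text{ active}}D([s]),\qquad Y=\overline{D},\qquad
E=\overline{\bigcup_{s\text{ active}}E([s])}.
\]
Both unions are directed, so $Y$ is a closed subspace of $X$ and $E$ is a closed subspace of
$X^{*}$. We have to show that $x\in Y$.

If $s$ is active, then $N([s])\subset B_{Y}$, and by \eqref{norming} the space $Y$ norms every
element of $E([s])$. Hence $Y$ norms every element of $E$.

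Now let $t\in\mathbb{Q}$ and $z\in D$, say $z\in D([s])$ with $s$ active, and put $g=b'(tx+z)$. If
$\xi_{\gamma}(g)\neq0$, then the string $(s,\gamma)$ is active, so $E_{\gamma}\subset E$. By
Lemma \ref{coordinates}(2), $g\in E$. The points $tx+z$ of this form are dense in the closed
subspace $Z=Y+\mathbb{R}x$, and $b'$ is continuous. Therefore $b'(w)\in E$ for every $w\in Z$.

Thus $Y$ norms $b'(w)$ for every $w\in Z$. Lemma \ref{ekeland}(2) gives $Y=Z$, that is,
$x\in Y$. $\blacksquare$

\medskip

For $\sigma\in\Sigma$ of length $k$ and positive integers $j$ and $m$, let
$\mathcal{F}_{\sigma,j,m}$ be the family of functions
\[
u_{s}(y)=h_{\sigma,s}(y)\;b\big(m(y-z_{j}([s]))\big),\qquad s\in\Gamma^{k}.
\]
There are countably many of these families. They consist of nonnegative $C^{p}$ functions, and
each of them is locally finite by Claim \ref{locfin}.

Let $x\in X$ and $r>0$. Choose $m$ with $2/m<r$, and then $\varepsilon\in(0,1/m)$ such that $b=1$
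on $B(0;m\varepsilon)$. Take $\sigma$, $s$ and $j$ from Claim \ref{recover}. The corresponding
$u_{s}\in\mathcal{F}_{\sigma,j,m}$ is positive at $x$. Its support lies in the closed ball of
radius $1/m$ about $z_{j}([s])$, and hence in $B(x;r)$. $\blacksquare$

\bigskip

Partitions of unity now follow by a standard argument (see \cite{To} and
\cite[Section VIII.3]{DGZ}), which we carry out directly on manifolds.

\begin{theorem}\label{partitions}
Let $1\leq p\leq\infty$, and let $X$ be a Banach space with a $C^{p+1}$ bump function. Then every
paracompact $C^{p}$ manifold $M$ modelled on $X$ admits $C^{p}$ partitions of unity. In particular,
so do $X$ and all its open subsets.
\end{theorem}

\noindent\textbf{Proof.\ \ }Let $\mathcal{U}$ be an open cover of $M$. A paracompact Hausdorff
space is regular. So there are a locally finite open cover $\{W_{i}\}_{i\in I}$ of $M$ and charts
$\kappa_{i}:U_{i}\to X$ onto open subsets of $X$, such that $\overline{W_{i}}\subset U_{i}$ and
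each $U_{i}$ lies in a member of $\mathcal{U}$.

Let $\mathcal{F}_{n}$ be as in Theorem \ref{base}. For each $i\in I$ and each
$u\in\mathcal{F}_{n}$ with $\supp u\subset\kappa_{i}(W_{i})$, extend $u\circ\kappa_{i}$ by zero to
$M$. Let $\mathcal{G}_{n}$ be the family of all these functions, indexed by the pairs $(i,u)$. For
fixed $i$ and $n$, the functions are $C^{p}$ and form a locally finite family on $U_{i}$, and they
all vanish on $M\setminus\overline{W_{i}}$. These two open sets cover $M$. Since $\{W_{i}\}$ is
locally finite, $\mathcal{G}_{n}$ is a locally finite family of $C^{p}$ functions on $M$. Each of
them is supported in a member of $\mathcal{U}$. By Theorem \ref{base}, at each point of $M$ some
member of $\bigcup_{n}\mathcal{G}_{n}$ is positive.

Let $S_{n}$ be the sum of the members of $\mathcal{G}_{n}$, which is a nonnegative $C^{p}$ function.
For $v\in\mathcal{G}_{n}$ put
\[
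\psi_{n,v}=v\cdot\theta\Big(\frac1n-\sum_{l<n}S_{l}\Big).
\]
Fix $x\in M$, and let $n$ be the least index with $S_{n}(x)>0$. Then $\psi_{n,v}(x)>0$ for some
$v\in\mathcal{G}_{n}$. Moreover, there are $c>0$ and a neighbourhood of $x$ on which $S_{n}>c$. On
this neighbourhood $\psi_{m,v}=0$ whenever $m>\max\{n,1/c\}$. Hence the whole family
$\{\psi_{n,v}\}$ is locally finite, and its sum $\psi$ is a strictly positive $C^{p}$ function. The
functions $\psi_{n,v}/\psi$ form the required partition of unity. $\blacksquare$

\medskip

\begin{remark}
{\em The additional derivative is used only in \eqref{tests}, where we need $\xi_{\gamma}\circ b'$
to be of class $C^{p}$. If $\xi_{\gamma}$ belonged to $X$, one could try to replace this directional
derivative by a difference quotient, which is as smooth as $b$. In general $\xi_{\gamma}$ lies only
in $X^{**}$, and we have no such substitute. For $p=\infty$ nothing is lost.}
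\end{remark}

\medskip

We return to extensions. Local $C^{p}$-extendability is defined for vector-valued maps on closed
subsets of manifolds just as in the Introduction.

\begin{theorem}\label{extension}
Let $1\leq p\leq\infty$, let $X$ be a Banach space with a $C^{p+1}$ bump function, and let $M$ be a
paracompact $C^{p}$ manifold modelled on $X$. Let $Z$ be any Banach space.
\begin{enumerate}
\item If $A\subset M$ is closed, every locally $C^{p}$-extendable map $f:A\to Z$ has a $C^{p}$
extension to $M$.
\item If $f:M\to Z$ and $\varepsilon:M\to(0,\infty)$ are continuous, there is a $C^{p}$ map
$g:M\to Z$ with $\|f(x)-g(x)\|<\varepsilon(x)$ for all $x\in M$.
\item If $A\subset X$ is closed, every continuous map $f:A\to Z$ has a continuous extension to $X$
which is $C^{p}$ on $X\setminus A$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Proof.\ \ }(1) Cover $M$ by open sets $U$ carrying $C^{p}$ maps $F_{U}:U\to Z$
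with $F_{U}=f$ on $A\cap U$. One of these sets is $M\setminus A$, with the zero map. By
Theorem \ref{partitions} there is a $C^{p}$ partition of unity $\{\varphi_{i}\}$ with each
$\supp\varphi_{i}$ contained in a member $U_{i}$ of the cover. Extend each $\varphi_{i}F_{U_{i}}$ by
zero. Then $\sum_{i}\varphi_{i}F_{U_{i}}$ is $C^{p}$ on $M$ and equals $f$ on $A$.

(2) For $a\in M$, the set $U_{a}=\{x:\|f(x)-f(a)\|<\varepsilon(x)\}$ is an open neighbourhood of
$a$. Take a $C^{p}$ partition of unity $\{\varphi_{i}\}$ with $\supp\varphi_{i}\subset U_{a_{i}}$,
and put $g=\sum_{i}\varphi_{i}f(a_{i})$.

(3) We may assume that $\emptyset\neq A\neq X$. Dugundji's theorem \cite{D} states that a continuous
map from a closed subset of a metric space into a Banach space extends continuously to the whole
space. Let $F_{0}:X\to Z$ be such an extension of $f$. By (2) there is a $C^{p}$ map $g$ on
$X\setminus A$ with $\|F_{0}(x)-g(x)\|<\dist(x,A)$. The map equal to $f$ on $A$ and to $g$ elsewhere
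is as required. $\blacksquare$

\medskip

In the class $C^{\infty}$ these results are characterizations.

\begin{theorem}\label{equivalence}
For a Banach space $X$ the following are equivalent.
\begin{enumerate}
\item $X$ has a $C^{\infty}$ bump function.
\item $X$ admits $C^{\infty}$ partitions of unity.
\item Every locally $C^{\infty}$-extendable real function on a closed subset of $X$ has a
$C^{\infty}$ extension to $X$.
\item Every continuous real function on $X$ is a uniform limit of $C^{\infty}$ functions.
\item Every continuous real function on a closed set $A\subset X$ has a continuous extension to $X$
which is $C^{\infty}$ on $X\setminus A$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Proof.\ \ }By Theorems \ref{partitions} and \ref{extension}, (1) implies the other
statements. If (2) holds, any nonzero member of a partition of unity subordinate to a cover by balls
is a bump. For the rest, fix a $C^{\infty}$ function $\tau$ on $\mathbb{R}$ with $\tau=0$ on
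$(-\infty,1/3]$ and $\tau=1$ on $[2/3,\infty)$. Put $f(x)=\max\{0,1-\|x\|\}$ and
$A=\{0\}\cup\{x:\|x\|\geq1\}$. Under (4), let $F$ be a $C^{\infty}$ function with $|F-f|<1/3$. Under
(3) or (5), let $F$ be the corresponding extension of $f|_{A}$. In each case $F$ is continuous on $X$
and $C^{\infty}$ off $A$, and $\tau\circ F$ is constant near each point of $A$. So $\tau\circ F$ is
of class $C^{\infty}$. It equals $1$ at the origin and $0$ outside the unit ball. $\blacksquare$

\medskip

We finish with the two situations considered in \cite{AFK}, namely submanifolds and subspaces. A
submanifold is called \emph{split} if, near each of its points, some chart identifies it with a
relatively open subset of a complemented subspace of the model space.

\begin{corollary}
Let $M$ be a paracompact $C^{\infty}$ manifold modelled on a Banach space with a $C^{\infty}$ bump
function, and let $N$ be a closed split $C^{\infty}$ submanifold of $M$. Then, for
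$1\leq p\leq\infty$, every $C^{p}$ map from $N$ into a Banach space extends to a $C^{p}$ map on $M$.
\end{corollary}

\noindent\textbf{Proof.\ \ }In a chart as above, composition with a bounded projection onto the
subspace gives a local extension. Apply Theorem \ref{extension}(1). $\blacksquare$

\medskip

For subspaces which need not be complemented we obtain a differentiable extension theorem of the
kind studied by Koc and Kol\'a\v{r} \cite{KK}. The use of the Bartle--Graves theorem to extend the
derivative is taken from \cite{AFK}. In contrast with \cite{AFK}, no separability is assumed, but we
do not claim that $F':X\to X^{*}$ is continuous at the points of $Y$.

\begin{corollary}
Let $X$ be a Banach space with a $C^{\infty}$ bump function, $Y\subset X$ a closed subspace, and
$f:Y\to\mathbb{R}$ a $C^{1}$ function. Then $f$ has an extension $F:X\to\mathbb{R}$ which is
Fr\'echet differentiable everywhere and $C^{\infty}$ on $X\setminus Y$, and such that the restriction
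of $F'$ to $Y$ is a continuous map into $X^{*}$.
\end{corollary}

\noindent\textbf{Proof.\ \ }By the Bartle--Graves theorem (see \cite[Chapter VII]{DGZ}), a bounded
linear surjection between Banach spaces has a continuous right inverse $T$ with $\|T(z)\|\leq C\|z\|$
for some constant $C$. Let $H$ be such an inverse for the restriction map $X^{*}\to Y^{*}$, and let
$T$ be one for the quotient map $q:X\to X/Y$. Then $R(x)=x-T(q(x))$ is a continuous retraction onto
$Y$ with $\|x-R(x)\|\leq C\dist(x,Y)$. Put $G=H\circ f':Y\to X^{*}$ and
\[
F_{0}(x)=f(R(x))+G(R(x))\big(x-R(x)\big).
\]
This is a continuous extension of $f$. For $y\in Y$ and $x\in X$,
\begin{align*}
F_{0}(x)-f(y)-G(y)(x-y)&=\big[f(R(x))-f(y)-f'(y)(R(x)-y)\big]\\
&\quad+\big(G(R(x))-G(y)\big)\big(x-R(x)\big).
\end{align*}
We have $\|x-R(x)\|\leq C\|x-y\|$ and $\|R(x)-y\|\leq(C+1)\|x-y\|$. So both terms on the right are
$o(\|x-y\|)$ as $x\to y$, and $F_{0}'(y)=G(y)$. By Theorem \ref{extension}(2) there is a $C^{\infty}$
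function $g$ on $X\setminus Y$ with $|g(x)-F_{0}(x)|<\dist(x,Y)^{2}$. Let $F=f$ on $Y$ and $F=g$
elsewhere. Then $F$ is differentiable at every $y\in Y$, with $F'(y)=G(y)$. $\blacksquare$

\medskip

\begin{remark}
{\em H\'ajek and Haydon \cite{HH} raise the question whether a smooth bump can always be improved to
one which equals $1$ on $B_{X}$ and vanishes for $\|x\|\geq1+\varepsilon$, and they answer it for the
spaces $C(K)$. For $C^{\infty}$ bumps the answer is positive in every Banach space and for every
equivalent norm: apply Theorem \ref{extension}(1) with
$A=B_{X}\cup\{x:\|x\|\geq1+\varepsilon\}$.}
\end{remark}

\end{document}
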